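\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{inftheorem}{Informal Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\operatorname{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bench}{\mathrm{EARev}(\D,\mathrm{BuyMany})}
\newcommand{\lthree}{\log^{(3)}}
\newcommand{\lfour}{\log^{(4)}}

\title{Sequential Item Pricing Loses a Super-Logarithmic Factor\\ in Revenue for Subadditive Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For one buyer and $m$ items, item pricing approximates the optimal buy-many revenue within $\Theta(\log m)$. For many subadditive buyers, Chawla, Christou, Dang, Huang, Kehne and Rezvan proved an $O(\log^2 m)$ bound for sequential item pricing and asked whether the additional loss is necessary. We show that some additional loss is necessary, and that the optimal ratio is
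\[
\log m\cdot(\log\log\log m)^{1-o(1)}.
\]
Our main result is the lower bound. It holds for identically distributed buyers, against adaptive, personalized and randomized prices, and even when the benchmark is a single price on the grand bundle. The same instance shows that adaptive item prices lose a factor $(\log\log\log m)^{1-o(1)}$ in welfare.

The construction uses low-value buyers whose purchases record which items the seller was protecting when they arrived. We also show that the additional loss is specific to posted prices: a seller who may run simultaneous first-price auctions recovers the optimal ratio $O(\log m)$.
\end{abstract}

\section{Introduction}

Prophet inequalities have shown that limited supply is often a minor obstacle in mechanism design. A seller with $m$ items can meet her buyers one at a time, post a price on each unsold item, and let each buyer take what he likes. For fractionally subadditive (XOS) buyers, such a \emph{sequential item pricing} obtains half of the optimal welfare \cite{FGL15}.

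For revenue one needs a restricted benchmark, because no simple mechanism approximates the optimum when item values are correlated \cite{BCKW15,HN19}. A natural choice is the best \emph{buy-many} mechanism, in which a buyer gains nothing by purchasing several options from the menu. With one buyer, item pricing is within $\Theta(\log m)$ of this benchmark \cite{BCKW15,CTT22}. With many unit-demand, additive or gross substitutes buyers the ratio is still $\Theta(\log m)$, even against the ex ante relaxation \cite{CRTT23,CCDHKR24}. In these cases competition for items costs only a constant.

Is the same true for all buyers without complementarities? Chawla et al.~\cite{CCDHKR24} obtained $O(\log^2m)$ for subadditive buyers through a contention resolution scheme for revenue. The only known lower bound was the single-buyer $\Omega(\log m)$. We determine the ratio up to a quadruply logarithmic factor. Below, $\log^{(i)}$ is the $i$-fold iterated logarithm.

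\subsubsection*{The cost of competition for revenue}

\begin{inftheorem}
There are i.i.d.\ subadditive buyers for whom one price on the grand bundle earns $\Omega(\log m\cdot\lthree m/\lfour m)$ times the revenue of every sequential item pricing.
\end{inftheorem}

The seller here may change all prices after every buyer, randomize, withhold items, and observe the valuations of past buyers. Thus no improvement in contention resolution can bring sequential item pricing down to the single-buyer ratio. We complement this with two positive results.

\begin{inftheorem}
For independent subadditive buyers, sequential item pricing approximates the ex ante buy-many revenue within $O(\log m\cdot\lthree m)$. The better of sequential item pricing and simultaneous first-price auctions approximates it within $O(\log m)$.
\end{inftheorem}

The proofs also apply to welfare. D\"utting, Kesselheim and Lucier \cite{DKL20} obtained an $O(\log\log m)$ approximation with static item prices and conjectured that a constant is possible. Our instance rules this out even for adaptive prices. Table~\ref{tab} collects the bounds.

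\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|}
\hline
 & Upper bound & Lower bound\\ \hline
Revenue, earlier work & $O(\log^2m)$ \cite{CCDHKR24} & $\Omega(\log m)$ \cite{BCKW15}\\ \hline
Revenue, Theorems~\ref{thm:lower} and~\ref{thm:upper} & $O(\log m\cdot\lthree m)$ & $\Omega(\log m\cdot\lthree m/\lfour m)$\\ \hline
Welfare, earlier work & $O(\log\log m)$ \cite{DKL20} & constant\\ \hline
Welfare, Corollary~\ref{cor:welfare} & $O(\lthree m)$ & $\Omega(\lthree m/\lfour m)$\\ \hline
\end{tabular}
\caption{Approximation ratios of sequential item pricing for subadditive buyers. Revenue is compared with the ex ante buy-many benchmark.}
\label{tab}
\end{table}

\subsubsection*{Designing the hard instance}

The instance has, in expectation, one valuable buyer, the \emph{patron}, who values the grand bundle at $g\approx\lthree m/\lfour m$. He is hidden among many \emph{blockers} of negligible total value. Call a set \emph{cheap} if he can afford it at a typical moment of some sequential item pricing. His value for a set is essentially the number of cheap sets needed to cover it. On cheap sets his value is at most $1$, and we spread it over $\Theta(\log m)$ scales of bundle size so that he pays only $O(1/\log m)$. The work lies in proving that $g$ cheap sets cannot cover the items.

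These sets come from $g$ unrelated runs, possibly of different mechanisms. Each blocker buys a very sparse set, which the seller could protect with high prices while keeping it affordable for the patron. The main danger is therefore circular: two runs might each protect the items sold in the other. To prevent this, a blocker buys from a pseudorandom set indexed by a \emph{tag}. The tag contains his own random name and the names attached to every set that the current prices treat unusually. A run that protects this purchase thereby refers to all of those names. A cycle of protection would then require some seller to guess a name that has not yet been drawn.

Two further steps are needed. Blockers are ordinary utility maximizers, so their valuations must make them choose the right tag. The seller is also adaptive, so the patron may see prices that no blocker has seen. A sunflower argument shows that she can only rarely post prices that are new in any way that matters.

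\subsubsection*{Organization}

Section~\ref{sec:prelim} states the results formally. Section~\ref{sec:instance} builds the instance and reduces the lower bound to three lemmas, which are proved in Sections~\ref{sec:read}--\ref{sec:cover}. Sections~\ref{sec:upper} and~\ref{sec:auction} prove the positive results. Related work and open problems are in Sections~\ref{sec:related} and~\ref{sec:open}.

\section{Definitions and Statements of Results}\label{sec:prelim}

There are $m\ge2$ items and $n$ buyers. Buyer $i$ draws $v_i$ independently from a known, finitely supported distribution $\D_i$, and $\D=\D_1\times\dots\times\D_n$. Valuations are monotone, vanish on $\emptyset$, and are subadditive: $v(S\cup T)\le v(S)+v(T)$. Logarithms are binary unless written $\ln$. For $c\in[0,\infty]^m$, let $c(S)=\sum_{j\in S}c_j$ and $u(v,c)=\max_S\,(v(S)-c(S))$. A maximizing set is \emph{demanded}.

In a sequential item pricing, the seller shows each arriving buyer a vector $c$ that is infinite on sold items, and he buys a demanded set. The vector may be random and may depend on everything about earlier buyers. Ties may be broken in any way that does not depend on later buyers.

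\subsection{The Buy-Many Benchmark}

A menu assigns prices to lotteries over bundles. We use only one property of buy-many menus \cite{CTT22}: a buyer who adaptively purchases a sequence of lotteries, and keeps the union of the outcomes, does no better than with his favorite single lottery. A single price for the grand bundle is a buy-many menu.

In the ex ante relaxation \cite{CRTT23}, each buyer $i$ faces a random buy-many menu drawn independently of $v_i$, and receives a random bundle $S_i$. The bundles must satisfy
\begin{equation}\label{eq:exante}
\sum_i\Pr[j\in S_i]\le1\qquad\text{for every item }j.
\end{equation}
The supremum of the total expected payment is $\bench$.

\subsection{Main Results}

\begin{theorem}\label{thm:lower}
For every sufficiently large $m$, there are $g=\Omega(\lthree m/\lfour m)$ and an instance with $n\le m$ i.i.d.\ subadditive buyers such that:
\begin{enumerate}[(a)]
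\item one anonymous price on the grand bundle earns $\Omega(g)$, and $\bench\ge g/2$;
\item every sequential item pricing has expected revenue $O(1/\log m)$ and expected welfare at most $2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:upper}
For independent subadditive buyers arriving in any fixed order, some sequential item pricing earns $\bench/O(\log m\cdot\lthree m)$.
\end{theorem}

\begin{corollary}\label{cor:welfare}
For subadditive buyers, the worst-case welfare ratio of item pricing lies between $\Omega(\lthree m/\lfour m)$ and $O(\lthree m)$. The lower bound holds for adaptive personalized prices, and the upper bound is achieved by static anonymous prices.
\end{corollary}

In \emph{simultaneous first-price auctions with multipliers}, the seller privately tells each buyer $i$ a random number $\gamma_i\ge1$. Buyers bid on each item from a finite grid. Each item goes to a highest positive bidder, with ties broken uniformly and independently. Buyer $i$ pays $\gamma_i$ times the sum of his winning bids. This game is finite, so it has a mixed Bayes--Nash equilibrium.

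\begin{theorem}\label{thm:auction}
For independent subadditive buyers, revenue $\bench/O(\log m)$ is earned either by a sequential item pricing, or by simultaneous first-price auctions with multipliers in every Bayes--Nash equilibrium.
\end{theorem}

With one buyer both formats are random item pricings, so this ratio is optimal \cite{BCKW15}.

\section{The Hard Instance (Proof of Theorem~\ref{thm:lower})}\label{sec:instance}

\paragraph{Parameters.} For a large integer $g$, put
\[
R=(4g^2)^g,\qquad w=2^R,\qquad k=10w^2,\qquad N_0=2^k,\qquad N_r=N_{r-1}^{\,k},\qquad Z=N_{R+1}.
\]
By making up to half of the items worthless, we may assume that $m$ is a power of two. Choose the largest $g$ with $Z^{20}\le m$. We have $\log\log Z^{20}=O(R^2)$, so maximality gives $\log\log m=2^{O(g\log g)}=R^{O(1)}\le k$. Hence
\[
g=\Omega(\lthree m/\lfour m)\qquad\text{and}\qquad \log m\le N_0 .
\]
Note that $N_0$ exceeds any fixed polynomial in $g$, $R$ and $w$. For each \emph{level} $r\in[R]$, define a density, a price scale and an arrival rate:
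\[
\sigma_r=1/N_r,\qquad \tau_r=N_{r-1}^{2w}/m,\qquad B_r=N_{r-1}^{5w^2}=\sqrt{N_r}.
\]
Then $1+B_1+\dots+B_r\le N_r$ for $0\le r\le R$. Finally, let $\delta=1/N_0$ and $\Delta=N_R^{2w}$, so that $\Delta^g\le Z^{1/5}$.

\paragraph{Tags and holes.} A \emph{name} is an element of $[Z^9]$. A \emph{tag} $\omega$ consists of a level, a name $\lambda$, and sets of names $\Lambda_1(\omega),\dots,\Lambda_g(\omega)$ with $|\Lambda_h(\omega)|\le\Delta^h$. Put $\Lambda_0(\omega)=\{\lambda\}$. We say that $\omega$ \emph{cites} $\omega'$ if
\[
\Lambda_{h-1}(\omega')\subseteq\Lambda_h(\omega)\qquad\text{for all }h\in[g].
\]
Given a level, a name and a set $I$ of at most $\Delta$ tags, the tag \emph{built from} $I$ has $\Lambda_h=\bigcup_{\omega'\in I}\Lambda_{h-1}(\omega')$ for $h\in[g]$. It cites every member of $I$.

Each tag $\omega$ has a \emph{hole} $H_\omega\subseteq[m]$. For a set $K$ of tags, write $H_K=\bigcap_{\omega\in K}H_\omega$, with $H_\emptyset=[m]$, and let $\sigma(K)=\prod_{\omega\in K}\sigma_{\mathrm{level}(\omega)}$. The \emph{mass} on $K$ of a function $f:[m]\to\mathbb R$ is
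\[
f[K]=\frac1{m\,\sigma(K)}\sum_{j\in H_K}f(j).
\]
We identify sets of items with their indicator functions. We fix the holes so that
\begin{equation}\label{eq:pseudo}
\big|\one[K]-1\big|\le Z^{-8}\qquad\text{whenever }|K|\le2w+2,
\end{equation}
where $\one$ is the constant function. To see that this is possible, put each item in each level-$r$ hole independently with probability $\sigma_r$. There are at most $RZ^9(Z^9+1)^{g\Delta^g}$ tags, and so at most $e^Z$ such sets $K$. Each has $\sigma(K)\ge1/Z$. By Hoeffding's inequality, each violates \eqref{eq:pseudo} with probability at most $2\exp(-2mZ^{-18})\le2\exp(-2Z^2)$.

\paragraph{Influential tags.} For $0\le r\le R$, let $D_{r,\epsilon}(f)$ be the set of tags $\omega$ of level at most $r$ such that
\[
\big|f[K\cup\{\omega\}]-f[K]\big|>\epsilon
\]
for some set $K$ of at most $w$ tags of level at most $r$. We abbreviate $D_r=D_{r,\delta}$. A bounded function has few influential tags. The proof is an orthogonality argument, given in Appendix~\ref{app}.

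\begin{lemma}\label{lem:influence}
If $f:[m]\to[0,1]$ and $Z^{-3}\le\epsilon\le1$, then $|D_{r,\epsilon}(f)|\le N_r^{w+2}/\epsilon^2$. In particular, this number is at most $Z^7$, and it is at most $N_r^{2w}$ when $\epsilon\ge\delta/4$.
\end{lemma}

\paragraph{The blockers.} A blocker of level $r$ draws three things uniformly and independently: a name $\lambda$, a threshold $y\in\{\tau_r(1+i/Z^2):i\in[Z^2]\}$, and a \emph{probe} $P\subseteq[m]$ of size $\sigma_rm$.

For $Y\subseteq P$, let $I(Y)=D_{R,\delta/2}(Y/\sigma_r)$. Let $\omega(Y)$ be the tag of level $r$ and name $\lambda$ built from $I(Y)$, or from $\emptyset$ if $|I(Y)|>\Delta$. With $V_r=8\tau_r\sigma_rm$, the blocker values a nonempty set $X$ at
\begin{equation}\label{eq:blocker}
V_r+\max_{Y\subseteq X\cap P}\Big(y|Y|+3\tau_r\big|(X\cap H_{\omega(Y)})\setminus P\big|\Big).
\end{equation}
This is monotone and lies in $[V_r,2V_r]$, so the valuation is subadditive. At prices $c$, the blocker's \emph{offer} is the set $O=\{j:c_j<y\}$. It contains every item of price at most $\tau_r$.

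\begin{lemma}\label{lem:read}
Fix prices $c$, a level $r$, and at most $Z^2$ forbidden names. With probability at least $1-2/Z$, a level-$r$ blocker's name is not forbidden, and for every set $X$ that he demands there is a tag $\omega$, with his level and name, such that
\begin{enumerate}[(i)]
\item $\omega$ cites every tag in $D_R(O)$, and $\omega\notin D_R(O)$;
\item $X[K]\ge O[K]-\delta$ whenever $\omega\in K$ and $|K|\le w$.
\end{enumerate}
\end{lemma}

\paragraph{Histories and cheap sets.} A \emph{history} is a finite sequence of entries $(r_t,O_t)$, each a level and a set of items. In a run of a mechanism, the history lists the levels and offers of the blockers so far. A history is \emph{sound} if its entries can be given tags $\omega_t$ of level $r_t$ and pairwise disjoint sets $X_t$, so that each triple $(\omega_t,O_t,X_t)$ satisfies (i) and (ii), and
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
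\item if $s<t$, then the name of $\omega_t$ belongs to none of the sets $\Lambda_h(\omega_s)$.
\end{enumerate}
An entry is \emph{recent} if no entry of lower level follows it. An \emph{$r$-cell} is a set of fewer than $2^r$ tags, all of level at most $r$. The only $0$-cell is $\emptyset$.

\begin{definition}\label{def:familiar}
Prices $c$ are \emph{familiar at level $r$} after a history if the following holds. Let $K$ be any $(r-1)$-cell on which $\{j:c_j\le\tau_r\}$ has mass at least $1/(2g)$, and let $\Phi$ be any set of at most $N_{r-1}^{3w}$ tags. Then there are a recent entry $(r,O)$ and an $(r-1)$-cell $K'$ with
\[
O[K']\ge\frac1{2g},\qquad (K'\setminus K)\cap\Phi=\emptyset,\qquad (K\setminus K')\cap D_{r-1}(O)=\emptyset .
\]
\end{definition}

Informally, wherever the current prices are low, a recent blocker saw low prices on a compatible cell.

\begin{definition}
A set $X$ is \emph{cheap} if $c(X)\le g$ for some prices $c$ that are familiar at every level after some sound history.
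\end{definition}

This definition involves neither a mechanism nor the patron, so we may use it to define his valuation. The next lemma is the core of the proof.

\begin{lemma}\label{lem:cover}
The union of any $g$ cheap sets misses more than $g\sqrt m$ items.
\end{lemma}

\paragraph{The patron.} Let $\kappa(X)$ be the least number of cheap sets that cover $X$, with $\kappa(\emptyset)=0$ and $\kappa(X)=\infty$ if there is no cover. A patron draws $\ell$ uniformly from $[L]$, where $L=\lfloor\frac12\log m\rfloor$, and has valuation
\[
v_\ell(X)=\min\Big\{g,\ \min_{F\subseteq X}\big(\kappa(X\setminus F)+2^{-\ell}|F|\big)\Big\}.
\]
Restricting $F$ shows that $v_\ell$ is monotone. Taking unions of covers and of the sets $F$ shows that it is subadditive. Lemma~\ref{lem:cover} gives $v_\ell([m])=g$. On cheap sets, $v_\ell$ agrees with
\[
d_\ell(X)=\min\{1,2^{-\ell}|X|\}.
\]

\paragraph{The distribution.} There are $n=Z$ independent buyers. Each is a patron with probability $1/n$, a level-$r$ blocker with probability $B_r/n$ for each $r\in[R]$, and otherwise values everything at zero. A round is \emph{good} if the history before it is sound and the posted prices are familiar at every level. Whether a round is good is independent of the type of its buyer.

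\begin{lemma}\label{lem:familiar}
Under any sequential item pricing, the expected number of rounds that are not good is at most $n/(gN_0)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The blockers' values for $[m]$ have expected sum at most
\[
\sum_r2B_rV_r=16\sum_rN_{r-1}^{2w-5w^2}\le1/N_0 .
\]
In particular $2V_r\le1$ for every $r$, so exactly the patrons accept the grand bundle at price $g/2$. A patron appears with probability at least $1-1/e$. Offering this menu to every buyer also satisfies \eqref{eq:exante} and has total expected payment $g/2$. This proves (a).

For (b), blockers contribute at most $1/N_0$ to the expected welfare, and hence to the revenue. By Lemma~\ref{lem:familiar}, so do patrons in rounds that are not good.

Consider a patron in a good round with prices $c$. Every set of price at most $g$ is cheap. Every other set has negative utility under both $v_\ell$ and $d_\ell$. So he behaves as if his valuation were $d_\ell$, and receives value at most $1$. He buys a cheapest set of some size, takes only items of price at most $2^{-\ell}$, and takes at most $2^\ell$ items if he pays anything.

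Let $\ell^*$ be the largest integer $\ell\ge1$ such that at least $2^\ell$ items cost at most $2^{-\ell}$, or $0$ if there is none. If $\ell\le\ell^*$, he pays at most $2^{\ell-\ell^*}$. If $\ell>\ell^*$, he buys fewer than $2^{\ell^*+1}$ items and pays at most $2^{\ell^*+1-\ell}$. These bounds sum to at most $4$, so his expected payment is at most $4/L$.

There is one patron in expectation. The welfare is thus at most $1+2/N_0$, and the revenue is at most $4/L+2/N_0=O(1/\log m)$.
\end{proof}

\section{Blockers Can Read Prices (Proof of Lemma~\ref{lem:read})}\label{sec:read}

The blocker would like to buy exactly the probe items in $O$, and this sample reveals the influential tags of $O$. We must check that he does not distort the sample in order to obtain a better hole. He does not, because all holes bearing a random name give him almost the same utility.

Write $\tau=\tau_r$ and $\sigma=\sigma_r$, and let $h(j)=\max\{0,1-c_j/(3\tau)\}$. Call item $j$ \emph{marginal} if $|c_j-y|<\tau/(2Z^2)$. We use three events.
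\begin{enumerate}[(E1)]
\item At most $m/Z$ items are marginal.
\item The name $\lambda$ is not forbidden, and is not the name of a tag in $D_R(O)\cup D_{R,Z^{-3}}(h)$.
\item For $f\in\{\one,O,h\}$ and all $K$ with $|K|\le w+1$, we have $\big|(fP)[K]/\sigma-f[K]\big|\le Z^{-3}$, where $fP$ is the pointwise product.
\end{enumerate}
Each item is marginal for at most one value of $y$, so (E1) fails with probability at most $1/Z$ by Markov's inequality. Now condition on $y$, which fixes $O$. By Lemma~\ref{lem:influence}, (E2) fails with probability at most $3Z^7/Z^9$. For (E3), it suffices that the mean of $fH_K$ over $P$ be within $Z^{-4}$ of its mean over $[m]$. Hoeffding's inequality holds for sampling without replacement \cite{Hoeffding63}, and $|P|\ge Z^{19}$. So (E3) fails with probability at most $6e^Z\exp(-2Z^{11})$. All three events hold with probability at least $1-2/Z$, and we assume them from now on.

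\paragraph{The blocker's choice.} For $Y\subseteq P$, define
\[
\Psi(Y)=\sum_{j\in Y}(y-c_j)+3\tau\sum_{j\in H_{\omega(Y)}\setminus P}h(j).
\]
Without the term $V_r$ in \eqref{eq:blocker}, his best utility would be $\max\Psi\ge0$. We claim that for every demanded $X$, some maximizer $Y$ of $\Psi$ satisfies
\begin{equation}\label{eq:buys}
X\supseteq(O\cap H_{\omega(Y)})\setminus P .
\end{equation}
If $\max\Psi>0$, it is attained with a nonempty set, so $X$ has utility $V_r+\max\Psi$. Let $Y$ attain the maximum in \eqref{eq:blocker} for $X$. Then $Y$ maximizes $\Psi$, and $X$ contains every item of $H_{\omega(Y)}\setminus P$ priced below $3\tau$. This gives \eqref{eq:buys}. If $\max\Psi=0$, then $Y=\emptyset$ is a maximizer and the right side of \eqref{eq:buys} is empty.

\paragraph{The sample is barely distorted.} For every tag $\omega$ of level $r$ and name $\lambda$, events (E2) and (E3) show that
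\[
\sum_{j\in H_\omega\setminus P}h(j)=m\sigma\big(h[\{\omega\}]-(hP)[\{\omega\}]\big)
\]
is within $mZ^{-3}$ of $m\sigma(1-\sigma)h[\emptyset]$. So the second term of $\Psi$ varies by at most $6\tau mZ^{-3}$. Comparing $Y$ with $P\cap O$ gives
\[
\sum_{j\in Y\triangle(P\cap O)}|y-c_j|\le6\tau mZ^{-3}.
\]
The symmetric difference therefore has at most $12m/Z$ items that are not marginal, and at most $13m/Z$ items in all. With (E3), for every $K$ with $|K|\le w+1$,
\[
\big|Y[K]/\sigma-O[K]\big|\le13N_R^{w+2}/Z+Z^{-3}\le\delta/8 .
\]
It follows that $D_{R,\delta}(O)\subseteq I(Y)\subseteq D_{R,\delta/4}(O)$. Lemma~\ref{lem:influence} gives $|I(Y)|\le\Delta$, so $\omega=\omega(Y)$ cites every tag in $D_R(O)$. By (E2), $\omega\notin D_R(O)$. This proves (i).

If $\omega\in K$, then $H_K\subseteq H_\omega$, and \eqref{eq:buys} gives $X[K]\ge O[K]-P[K]$. By (E3) and \eqref{eq:pseudo}, $P[K]\le2\sigma\le\delta$. This proves (ii). \qed

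\section{Prices Are Almost Always Familiar (Proof of Lemma~\ref{lem:familiar})}\label{sec:familiar}

\paragraph{Soundness.} Apply Lemma~\ref{lem:read} to each blocker as he arrives. Forbid all names that occur in the tags of earlier blockers; there are at most $n(g+1)\Delta^g\le Z^2$ of them. Purchases are disjoint, so the history stays sound until some application of the lemma fails. This happens with probability at most $(2/Z)\sum_rB_r\le N_0^{-2}$.

\paragraph{Familiarity.} A family of sets is a \emph{sunflower} if all its pairwise intersections equal one core. The parts of the sets outside the core are its \emph{petals}.

\begin{fact}[Erd\H{o}s and Rado \cite{ER60}]
Any family of more than $w!\,(p-1)^w$ distinct sets of size $w$ contains a sunflower with $p$ members.
\end{fact}

The same bound holds for a list of sets of size less than $w$, with repetitions allowed: pad each set with elements of its own.

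Fix a level $r$ and let $\varphi=N_{r-1}^{3w}$. A level-$r$ blocker is \emph{surprised} if the prices he sees are not familiar at level $r$. Divide time into periods at the arrivals of blockers of lower level. We claim that each period contains at most $N_{r-1}^{4w^2}$ surprised blockers.

For each surprised blocker $t$ in the period, choose $(K_t,\Phi_t)$ violating Definition~\ref{def:familiar}. His offer contains all items priced at most $\tau_r$, so $O_t[K_t]\ge1/(2g)$. If $s<t$ are two such blockers, then the entry of $s$ is recent when $t$ arrives. Yet this entry and the cell $K'=K_s$ do not satisfy the definition for $(K_t,\Phi_t)$. Hence
\begin{equation}\label{eq:cross}
(K_s\setminus K_t)\cap\Phi_t\ne\emptyset\qquad\text{or}\qquad(K_t\setminus K_s)\cap D_{r-1}(O_s)\ne\emptyset .
\end{equation}
Suppose that $p$ of the cells form a sunflower. For these cells, the differences in \eqref{eq:cross} are petals. Petals are disjoint, so each $\Phi_t$ and each $D_{r-1}(O_s)$ meets at most $\varphi$ of them. Counting pairs gives $\binom p2\le2\varphi p$, that is, $p\le4\varphi+1$. The number of surprised blockers is therefore at most $w!\,(4\varphi+1)^w\le N_{r-1}^{4w^2}$, as claimed.

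The expected number of periods is $1+B_1+\dots+B_{r-1}\le N_{r-1}$. Each round whose prices are unfamiliar at level $r$ produces a surprised blocker with probability $B_r/n$. The expected number of such rounds is thus at most
\[
\frac n{B_r}\cdot N_{r-1}^{4w^2+1}\le nN_0^{-2}.
\]
Adding over levels and including soundness, the expected number of rounds that are not good is at most $(R+1)nN_0^{-2}\le n/(gN_0)$. \qed

\section{Few Cheap Sets Cannot Cover the Items (Proof of Lemma~\ref{lem:cover})}\label{sec:cover}

Suppose that cheap sets $C^1,\dots,C^g$ cover all but $g\sqrt m$ items. For each $a\in[g]$, fix a sound history and prices $c^a$ witnessing that $C^a$ is cheap. We build a growing sequence of cells, and at each step we find a blocker who bought a noticeable part of the current cell. We then show that on one of these cells some history sells more than the total mass.

\paragraph{Building the cells.} Let $K_0=\emptyset$. At step $r\in[R]$ we have an $(r-1)$-cell $K_{r-1}$, and $\sigma(K_{r-1})\ge N_{r-1}^{-w}$. Each $C^a$ contains at most $g/\tau_r$ items with $c^a_j>\tau_r$. On $K_{r-1}$, these items and the uncovered items have total mass at most
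\[
\frac{g^2/\tau_r+g\sqrt m}{mN_{r-1}^{-w}}=g^2N_{r-1}^{-w}+\frac{gN_{r-1}^w}{\sqrt m}\le\frac14 .
\]
By \eqref{eq:pseudo}, there is an index $a_r$ such that $\{j:c^{a_r}_j\le\tau_r\}$ has mass at least $1/(2g)$ on $K_{r-1}$. Apply Definition~\ref{def:familiar} in history $a_r$, with $K=K_{r-1}$ and
\[
\Phi=\bigcup_{i<r}D_{r-1}(O_i),
\]
where $O_i$ is the offer selected at step $i$. This is allowed because $|\Phi|\le RN_{r-1}^{2w}\le N_{r-1}^{3w}$. We obtain a recent level-$r$ entry and an $(r-1)$-cell $K'_r$. Denote the offer, tag and purchase of this entry by $O_r$, $\omega_r$ and $X_r$, and put
\[
K_r=K_{r-1}\cup K'_r\cup\{\omega_r\}.
\]
This set has at most $2(2^{r-1}-1)+1<2^r$ tags, so it is an $r$-cell.

Define a directed graph on the steps $[R]$, with an edge $i\to r$ if $i<r$ and $\omega_r\in D_R(O_i)$. An edge means that step $r$ may undo what step $i$ achieved. This graph has two incompatible properties.

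\paragraph{Every interval has fewer than $4g^2$ sinks.} Let $J\subseteq[R]$ be an interval with last element $e$. Let $i\in J$ be a \emph{sink} of $J$, meaning that it has no edge to another element of $J$. Pass from $K'_i$ to $K_e$ by adding one tag at a time, in the following order.
\begin{itemize}
\item First add $K_{i-1}\setminus K'_i$. These tags avoid $D_{i-1}(O_i)$ by Definition~\ref{def:familiar}, and all tags present have level at most $i-1$.
\item Next add $\omega_i$, which is not in $D_R(O_i)$ by (i).
\item Then, for $r=i+1,\dots,e$, add $K'_r\setminus K_{r-1}$ followed by $\omega_r$. The former tags avoid $D_{r-1}(O_i)$ by the choice of $\Phi$, and all tags present at that time have level at most $r-1$. The tag $\omega_r$ is not in $D_R(O_i)$ because $i$ is a sink.
\end{itemize}
There are at most $w$ additions, and each changes the mass of $O_i$ by at most $\delta$. Since $\omega_i\in K_e$, property (ii) gives
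\[
X_i[K_e]\ge\frac1{2g}-(w+1)\delta\ge\frac1{3g}.
\]
Different steps select entries of different levels, so steps in the same history have disjoint purchases. As $\one[K_e]<4/3$, each of the $g$ histories accounts for fewer than $4g$ sinks.

\paragraph{Every path has at most $g$ vertices.} Otherwise there is a path from $i$ to $r$ with $h\in[g]$ edges and $a_i=a_r$. By (i), the tag at each vertex of the path cites the next one. Therefore $\Lambda_0(\omega_r)\subseteq\Lambda_h(\omega_i)$. The entry selected at step $r$ is recent and has level $r>i$. It thus comes after the entry selected at step $i$ in their common history. This contradicts (iii).

\paragraph{The contradiction.} We show by induction on $h$ that $|J|\le(4g^2)^h-1$ for every interval $J$ in which all paths have at most $h$ vertices. For $h=0$ the interval is empty. For $h\ge1$, delete the $s\le4g^2-1$ sinks of $J$. This leaves $s+1$ intervals, some possibly empty. A path inside one of them ends at a vertex that is not a sink of $J$, so it extends within $J$. Hence it has at most $h-1$ vertices, and
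\[
|J|\le s+(s+1)\big((4g^2)^{h-1}-1\big)\le(4g^2)^h-1 .
\]
Taking $J=[R]$ and $h=g$ contradicts $R=(4g^2)^g$. \qed

\section{A Nearly Matching Upper Bound (Proof of Theorem~\ref{thm:upper})}\label{sec:upper}

Fix random buy-many menus that satisfy \eqref{eq:exante} and have revenue $\Omega^*>0$ at least half the benchmark. Let $S_i$ be the bundles they allocate, and put
\[
M=8m^2\Omega^*,\qquad \hat v_i=\min\{v_i,M\},\qquad W=\sum_i\E[\hat v_i(S_i)].
\]
We first reduce to the case in which the capped welfare $W$ is large. We then find prices that secure this welfare whichever items are sold, and turn utility into revenue by random scaling.

\begin{fact}[Chawla, Teng and Tzamos \cite{CTT22}]\label{fact:scale}
If $\ln\gamma$ is uniform on $[\ln a,\ln b]$, then a buyer $v$ facing prices $\gamma c$ pays $(u(v,ac)-u(v,bc))/\ln(b/a)$ in expectation.
\end{fact}

This holds because, for almost every $\gamma$, the derivative of $u(v,\gamma c)$ is $-c(X)$ for any demanded set $X$.

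\begin{lemma}\label{lem:split}
Either $W\ge\Omega^*/4$, or some sequential item pricing earns at least $\Omega^*/(16\ln4m)$.
\end{lemma}

\begin{proof}
Fix a menu $p$. Following \cite{CTT22}, let $q_j$ be the infimum of $p(\xi)/\Pr_{S\sim\xi}[j\in S]$ over lotteries $\xi$ that can allocate $j$, or $\infty$ if there is none. By repeated purchases, the buyer can obtain any set $T$ at expected cost arbitrarily close to $q(T)$. So his utility from the menu is at least $u(v,q)$. If he chooses $\xi$ and $S\sim\xi$, then
\[
p(\xi)\le\E[v(S)-u(v,q)]\qquad\text{and}\qquad\E[q(S)]\le m\,p(\xi).
\]
Let $\pi_j=q_j+8m\Omega^*$ and $\psi=u(v,\pi/4m)-u(v,\pi)\ge0$. If $q(S)\le M$, then $v(S)-u(v,q)\le\min\{v(S),M\}$. If $q(S)>M$, then $\pi(S)\le2q(S)$, and so $v(S)-u(v,q)\le\psi+q(S)/(2m)$. Together these give $p(\xi)/2\le\E[\min\{v(S),M\}]+\psi$. Summing over buyers, $\Omega^*/2\le W+\sum_i\E[\psi_i]$.

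Suppose that $W<\Omega^*/4$. For buyer $i$, draw his menu and form the prices $\gamma\pi$, with $\gamma$ log-uniform on $[1/(4m),1]$. Let $s_i$ be his purchase probability and $\rho_i$ his expected payment at these prices when all items are available. Fact~\ref{fact:scale} gives $\sum_i\rho_i\ge\Omega^*/(4\ln4m)$. Every price is at least $2\Omega^*$, so $\rho_i\ge2\Omega^*s_i$.

While nothing has been sold, make this offer to each buyer with probability $\alpha=1/(2\max\{1,\sum_is_i\})$, and otherwise offer nothing. Each buyer finds all items unsold with probability at least $1/2$. The revenue is at least $\frac\alpha2\sum_i\rho_i\ge\min\{\frac14\sum_i\rho_i,\ \Omega^*/2\}$.
\end{proof}

Let $U(c)=\sum_i\E[u(\hat v_i,c)]$. Write $c\wedge c'$ for the coordinatewise minimum, and $c^T$ for $c$ with the prices on $T$ raised to $\infty$. Then
\begin{equation}\label{eq:U}
U(c\wedge c')\le U(c)+U(c')\qquad\text{and}\qquad W\le U(c)+c([m]).
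\end{equation}
For the first inequality, split a demanded set according to which vector is smaller and use subadditivity. For the second, sum $\hat v_i(S_i)\le u(\hat v_i,c)+c(S_i)$ and use \eqref{eq:exante}. Put $Q=\lceil\log\log2m\rceil$ and $d=1+\lceil\log(Q+1)\rceil=O(\lthree m)$.

\begin{lemma}\label{lem:robust}
If $W>0$, there are finite prices $c$, each at least $W/(21m)$, with $c(T)+U(c^T)\ge W/(21d)$ for every $T\subseteq[m]$.
\end{lemma}

\begin{proof}
Let $b=W/21$, and suppose that the lemma is false. Then every finite vector $c$ with entries at least $b/m$ has a \emph{blocking set} $T$, meaning that $c(T)+U(c^T)<b/d$.

\emph{Step 1: a binary search for every item.} Let $\mu$ be a probability vector on $[m]$ with all $\mu_j\ge1/(2m)$. We find $c$ with
\begin{equation}\label{eq:root}
U(c)\le b\qquad\text{and}\qquad\sum_j\sqrt{\mu_jc_j}\le3\sqrt b .
\end{equation}
Let $p_r=2^{2^r}$ for $0\le r\le Q$. A \emph{query} gives each item $j$ a grade $r$, prices it at $b\mu_jp_r\ge b/m$, and receives a blocking set. An item of grade $Q$ costs at least $b$, so it is never blocked.

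The first query gives every item grade $Q$. Set $x_j=-1$ and $y_j=Q$. In each later query, an item with $y_j-x_j\ge2$ gets grade $\lfloor(x_j+y_j)/2\rfloor$. This grade replaces $x_j$ if the item is blocked, and $y_j$ otherwise. All other items get grade $Q$. After $d$ queries, $y_j=x_j+1$ for every $j$.

Raise each query's prices to $\infty$ on its blocking set, and let $c$ be the minimum of the $d$ resulting vectors. Then $U(c)\le b$ by \eqref{eq:U}, and $c_j\le b\mu_jp_{y_j}$. Each item with $x_j\ge0$ was blocked at grade $x_j$, and the blocking sets have total price at most $b$. Hence $\sum_{j:x_j\ge0}\mu_jp_{x_j}\le1$. Now $\sqrt{p_{y_j}}$ equals $p_{x_j}$ if $x_j\ge0$, and $\sqrt2$ otherwise. This proves \eqref{eq:root}.

\emph{Step 2: two vectors suffice.} Let $\mathcal K=\{c\in[0,bp_Q]^m:U(c)\le b\}$, which is nonempty and compact. Let $z$ be the point of least Euclidean norm in the convex hull of $\{\sqrt c:c\in\mathcal K\}$, where roots are taken coordinatewise. Then $\langle z,\sqrt c\rangle\ge\|z\|^2$ for all $c\in\mathcal K$. If $z\ne0$, apply Step 1 with $\mu_j=\frac12(z_j^2/\|z\|^2+1/m)$ to get
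\[
\|z\|^2\le\langle z,\sqrt c\rangle\le\sqrt2\,\|z\|\sum_j\sqrt{\mu_jc_j}\le3\sqrt{2b}\,\|z\| .
\]
So $\|z\|^2\le18b$ in all cases. Write $z=\E\sqrt c$ for a distribution on $\mathcal K$, and draw $c,c'$ independently from it. Then
\[
\E\big[(c\wedge c')([m])\big]\le\sum_j\E\sqrt{c_jc'_j}=\|z\|^2\le18b .
\]
Since $U(c\wedge c')\le2b$, inequality \eqref{eq:U} gives $W\le20b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:split}, assume that $W\ge\Omega^*/4$. Take $c$ from Lemma~\ref{lem:robust} and let $\Gamma=1+672m^3$, so that $(\Gamma-1)c_j\ge M$ for all $j$. Offer buyer $i$ the unsold items at prices $\gamma_ic$, with independent log-uniform $\gamma_i\in[1,\Gamma]$. Let $T_i$ be the set sold before buyer $i$, let $T$ be the set sold in all, and let $\rho$ be the expected revenue. Clearly $\rho\ge\E[c(T)]$.

We also have
\[
u(v_i,c^{T_i})-u(v_i,\Gamma c^{T_i})\ge u(\hat v_i,c^{T_i}).
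\]
This is immediate if the subtracted term is zero. Otherwise a nonempty set is demanded at $\Gamma c^{T_i}$, and buying it at $c^{T_i}$ shows that the left side is at least $M$.

The set $T_i$ is independent of $(v_i,\gamma_i)$ and is contained in $T$. The function $A\mapsto\E_{v_i}[u(\hat v_i,c^A)]$ is nonincreasing. Fact~\ref{fact:scale} therefore gives $\rho\ln\Gamma\ge\E[U(c^T)]$. Adding the two bounds, $\rho(1+\ln\Gamma)\ge W/(21d)\ge\Omega^*/(84d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:welfare}]
The lower bound follows from Theorem~\ref{thm:lower}. Lemma~\ref{lem:robust} uses only \eqref{eq:U} and the continuity of $U$. It thus applies to uncapped valuations, with $(S_i)$ a welfare-optimal allocation. Post the resulting prices to every buyer. The revenue is $\E[c(T)]$, and as above the total expected utility is at least $\E[U(c^T)]$.
\end{proof}

\section{Item Auctions Avoid the Extra Loss (Proof of Theorem~\ref{thm:auction})}\label{sec:auction}

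We keep the notation of Section~\ref{sec:upper} and again assume that $W\ge\Omega^*/4$. Let $\epsilon=\Omega^*/(64m)$, and let $G=O(\log m)$ be the least integer with $(2^G-1)\epsilon\ge4M$. The multipliers are independent and uniform on $\{1,2,4,\dots,2^{G-1}\}$. Bids are multiples of $\epsilon$, up to a top bid that exceeds every possible value. The top bid wins with positive probability and costs more than the item can be worth, so it is not used in equilibrium.

Fix an equilibrium with revenue $\rho$. Let $a_j$ be $\epsilon$ plus the expected highest bid on item $j$, so that $a([m])\le\rho+\Omega^*/64$. We may assume that $a([m])\le M/8$, since otherwise $\rho\ge\Omega^*/2$. Let $U_i(v,\gamma)$ be the best-response utility of buyer $i$ with valuation $v$ and multiplier $\gamma$. By imitating his bid at $\gamma$ when his multiplier is $2\gamma$, we see that his expected payment at $\gamma$ is at least $U_i(v,\gamma)-U_i(v,2\gamma)$. Thus
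\begin{equation}\label{eq:telescope}
G\rho\ge\sum_i\E\big[U_i(v_i,1)-U_i(v_i,2^G)\big].
\end{equation}

We use the deviation of Feldman et al.~\cite{FFGL13}. Let $\beta$ be the vector of highest competing bids, and let $\beta'$ be an independent copy. Bidding $\beta'_j+\epsilon$ on each $j\in S$ wins at least $\{j\in S:\beta'_j\ge\beta_j\}$. This set has the same distribution as $\{j\in S:\beta_j\ge\beta'_j\}$, and together they cover $S$. By subadditivity, $U_i(v,1)\ge v(S)/2-a(S)$. We claim that for every $S$,
\[
U_i(v,1)-U_i(v,2^G)\ge\tfrac18\min\{v(S),M\}-a(S).
\]
If $v([m])\le M$, then $U_i(v,2^G)=0$ and the claim follows. Otherwise, consider a best response at multiplier $2^G$. If it wins something with probability at least $1/4$, then using it at multiplier $1$ gains at least $(2^G-1)\epsilon/4\ge M$. If not, then $U_i(v,2^G)\le v([m])/4$, and the difference is at least $v([m])/4-a([m])\ge M/8$.

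Apply the claim to $S_i$, and use \eqref{eq:exante} and \eqref{eq:telescope}. This gives $G\rho\ge W/8-a([m])$, and hence $(G+1)\rho\ge\Omega^*/64$. \qed

\section{Related Work}\label{sec:related}

\paragraph{Buy-many mechanisms.} The benchmark is due to Briest et al.~\cite{BCKW15} and Chawla, Teng and Tzamos \cite{CTT22}, and its ex ante version to Chawla, Rezvan, Teng and Tzamos \cite{CRTT23}. The closest work is \cite{CCDHKR24}, from which we take two ideas. The valuations $d_\ell$ adapt the low-revenue clauses of their XOS lower bound, and Lemma~\ref{lem:split} follows their separate treatment of very expensive items. Their $\Omega(\sqrt{\log m})$ lower bound is against ex ante \emph{item pricing}, and does not give $\omega(\log m)$ against buy-many revenue. Converting welfare into revenue through random prices appears earlier in Balcan, Blum and Mansour \cite{BBM08}.

\paragraph{Subadditive prophet inequalities.} Lemma~\ref{lem:robust} has the form of the key lemma of \cite{DKL20} and uses their doubly exponential scales. They average over the scales, whereas we search over them separately for each item. They also show that $\log\log m$ is tight for their equal-marginals analysis. Correa and Cristi \cite{CC23} obtained a constant-factor prophet inequality without item prices. Their mirror argument compares independent runs, and it motivates the circular protection that our tags exclude. MacRury et al.~\cite{MNPSSS26} made the result efficient, and Kroll et al.~\cite{KMRS26} improved the ratio to $4$. Both papers list a constant ratio for item prices as open. Valuations defined by minimum covers are used for lower bounds in \cite{DKL20,CZ26,KMRS26}.

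\paragraph{Simultaneous auctions.} Feldman et al.~\cite{FFGL13} proved a constant price of anarchy for subadditive bidders. When values are independent across items, Cai, Chen and Wu \cite{CCW23} showed that simultaneous auctions with entry fees or reserves earn a constant fraction of the optimal revenue. Theorem~\ref{thm:auction} allows arbitrary correlation across items and uses the weaker buy-many benchmark.

\paragraph{Digraphs without short cycles.} Our tags let one tag cite any small set of tags, while fresh names exclude short cycles. The idea is close to the digraphs of large girth in which every small set is dominated, which Anbalagan et al.~\cite{AHLNVW15} constructed by additive methods.

\section{Conclusion and Open Problems}\label{sec:open}

For subadditive buyers, sequential item pricing loses a factor $(\lthree m)^{1-o(1)}$ beyond the single-buyer ratio, in both revenue and welfare. Our bounds differ by a factor $\lfour m$, and we do not know which is tight. The gap arises because Lemma~\ref{lem:cover} needs $g^{\Theta(g)}$ levels to defeat $g$ cheap sets, while $g$ rounds of binary search handle only $2^{\Theta(g)}$ scales.

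Our lower bound uses the order of arrival in an essential way. It remains open whether $O(\log m)$ is possible when each buyer's item prices may depend on the reports of all other buyers. We have also not addressed the efficient computation of the prices in Theorem~\ref{thm:upper}.

\begin{thebibliography}{99}\small
\bibitem{AHLNVW15} Y.~Anbalagan, H.~Huang, S.~Lovett, S.~Norin, A.~Vetta, and H.~Wu. Large supports are required for well-supported Nash equilibria. arXiv:1504.03602, 2015.
\bibitem{BBM08} M.-F.~Balcan, A.~Blum, and Y.~Mansour. Item pricing for revenue maximization. In \emph{EC}, 2008.
\bibitem{BCKW15} P.~Briest, S.~Chawla, R.~Kleinberg, and S.~M.~Weinberg. Pricing lotteries. \emph{J. Econ. Theory}, 156:144--174, 2015.
\bibitem{CCW23} Y.~Cai, Z.~Chen, and J.~Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. arXiv:2310.07977, 2023.
\bibitem{CCDHKR24} S.~Chawla, D.~Christou, T.~Dang, Z.~Huang, G.~Kehne, and R.~Rezvan. A multi-dimensional online contention resolution scheme for revenue maximization. arXiv:2404.14679, 2024.
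\bibitem{CRTT23} S.~Chawla, R.~Rezvan, Y.~Teng, and C.~Tzamos. Buy-many mechanisms for many unit-demand buyers. In \emph{WINE}, 2023.
\bibitem{CTT22} S.~Chawla, Y.~Teng, and C.~Tzamos. Buy-many mechanisms are not much better than item pricing. \emph{Games Econ. Behav.}, 134:104--116, 2022.
\bibitem{CC23} J.~Correa and A.~Cristi. A constant factor prophet inequality for online combinatorial auctions. In \emph{STOC}, 2023.
\bibitem{CZ26} A.~Cristi and J.~Zhang. The optimal competitive ratio for subadditive online combinatorial auctions is less than 1/2. arXiv:2611.24920, 2026.
\bibitem{DKL20} P.~D\"utting, T.~Kesselheim, and B.~Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. In \emph{FOCS}, 2020.
\bibitem{ER60} P.~Erd\H{o}s and R.~Rado. Intersection theorems for systems of sets. \emph{J. London Math. Soc.}, 35:85--90, 1960.
\bibitem{FFGL13} M.~Feldman, H.~Fu, N.~Gravin, and B.~Lucier. Simultaneous auctions are (almost) efficient. In \emph{STOC}, 2013.
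\bibitem{FGL15} M.~Feldman, N.~Gravin, and B.~Lucier. Combinatorial auctions via posted prices. In \emph{SODA}, 2015.
\bibitem{HN19} S.~Hart and N.~Nisan. Selling multiple correlated goods: Revenue maximization and menu-size complexity. \emph{J. Econ. Theory}, 183:991--1029, 2019.
\bibitem{Hoeffding63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.
\bibitem{KMRS26} T.~Kroll, C.~MacRury, R.~Reiffenh\"auser, and S.~M.~Sundaram. An efficient 1/4-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643, 2026.
\bibitem{MNPSSS26} C.~MacRury, R.~Neogi, K.~Pashkovich, S.~Singla, S.~M.~Sundaram, and C.~Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026.
\end{thebibliography}

\appendix
\section{Few Tags Are Influential (Proof of Lemma~\ref{lem:influence})}\label{app}

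Let $A=N_r^{w+1}$ and $s=\lceil2A/\epsilon^2\rceil\le Z^7$. Suppose that $|D_{r,\epsilon}(f)|>(w+1)s$. Each witness $(K,\omega)$ involves at most $w+1$ tags. We can therefore greedily choose witnesses $(K_i,\omega_i)$ for $i\in[s]$ so that $\omega_i$ occurs in no earlier witness. Note also that $\omega_i\notin K_i$. Use the inner product $\langle f,f'\rangle=\frac1m\sum_jf(j)f'(j)$, and define
\[
\chi_i=\pm\left(\frac{H_{K_i\cup\{\omega_i\}}}{\sigma(K_i\cup\{\omega_i\})}-\frac{H_{K_i}}{\sigma(K_i)}\right),
\]
with the sign chosen so that $\langle f,\chi_i\rangle>\epsilon$.

Suppose first that, for a uniformly random item, membership in the holes were exactly independent with the nominal densities. Then $\langle\chi_i,\chi_i\rangle\le A$. For $i'<i$ we would have $\langle\chi_i,\chi_{i'}\rangle=0$, because the product contains the mean-zero factor $H_{\omega_i}/\sigma(\{\omega_i\})-1$, which is independent of the other factors.

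In fact, each inner product is a signed sum of four terms $|H_{K\cup K'}|/(m\sigma(K)\sigma(K'))$ with $|K|,|K'|\le w+1$. Under exact independence, such a term equals $1/\sigma(K\cap K')\le A$. By \eqref{eq:pseudo}, its true value differs from this by at most $AZ^{-8}$. Since $\|f\|\le1$, the Cauchy--Schwarz inequality gives
\[
s^2\epsilon^2<\Big\|\sum_i\chi_i\Big\|^2\le sA+4s^2AZ^{-8}\le2sA .
\]
This contradicts the choice of $s$. Hence $|D_{r,\epsilon}(f)|\le(w+1)s\le N_r^{w+2}/\epsilon^2$. \qed

\end{document}
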